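# Large deviations for Liouville quantum gravity spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$ we prove a large deviation principle, in the Gromov–Hausdorff–Prokhorov topology, for the unit-area $\gamma$-Liouville quantum gravity sphere with distances multiplied by $\varepsilon\to0$. If $d$ is the Hausdorff dimension of the surface, the speed is $\varepsilon^{-d/(d-1)}$. The rate function is finite only on real trees, where it equals $\kappa\int q^{-1/(d-1)}$, with $q$ the mass per unit length. For the Brownian sphere, $d=4$ and $\kappa=3/2$. We deduce the logarithmic tail asymptotics of the diameter, and the exponential decay of the geodesic two-point function with the exponent $1/d$ predicted by Ambjørn and Watabiki.

## 1. Introduction

Let $\mathbb M$ be the space of compact metric spaces $X=(X,D,\mu)$ carrying a Borel probability measure, up to measure-preserving isometry, with the Gromov–Hausdorff–Prokhorov topology. Write $\varepsilon X=(X,\varepsilon D,\mu)$. If $X$ is a real tree, let $\mathcal L_X$ be its length measure, that is, one-dimensional Hausdorff measure on the complement of the leaves. Let $|X|=\mathcal L_X(X)$, and let $q_X$ be the density of the absolutely continuous part of $\mu$ with respect to $\mathcal L_X$.

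Le Gall [LG1] recently proved that the rescaled Brownian continuum random tree satisfies a large deviation principle (LDP) with speed $\varepsilon^{-2}$ and rate function $2\int q_X^{-1}\,d\mathcal L_X$. His proof uses the fact that the tree is a continuous function of a Brownian excursion. We solve the corresponding problem for the canonical random surfaces, where no such continuous representation is available.

Fix $\gamma\in(0,2)$. Let $\mathbf S=(\hat{\mathbb C},\mathbf D,\boldsymbol\mu)$, with law $\mathbf P$, be the unit-area $\gamma$-Liouville quantum gravity (LQG) sphere [DKRV, DMS], with its LQG metric [DDDF, GM1] and area measure. Let $d=d_\gamma>2$ be its Hausdorff dimension [GP], and put

$$\alpha=\frac d{d-1},\qquad \mathcal E(X)=\begin{cases}\int q_X^{\,1-\alpha}\,d\mathcal L_X&\text{if $X$ is a real tree,}\\ \infty&\text{otherwise.}\end{cases}$$

The one-point space has $\mathcal E=0$. For other trees, Hölder's inequality gives $\mathcal E(X)\ge|X|^\alpha$. When $|X|<\infty$, equality holds exactly for $\mu=\mathcal L_X/|X|$.

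**Theorem 1.** *There is a constant $\kappa=\kappa_\gamma\in(0,\infty)$ such that the laws of $\varepsilon\mathbf S$ satisfy an LDP in $\mathbb M$, as $\varepsilon\to0$, with speed $\varepsilon^{-\alpha}$ and good rate function $\kappa\mathcal E$.*

The constant is defined in (4) below and depends on the multiplicative normalization of the metric. Le Gall's theorem has the same form with $d=2$.

Let $x,y$ be independent samples from $\boldsymbol\mu$. Up to a constant factor, the (integrated) geodesic two-point function at cosmological constant $\Lambda>0$ is

$$G_\Lambda(r)=\int_0^\infty a^{-4/\gamma^2}e^{-\Lambda a}\,\mathbf P\big(a^{1/d}\mathbf D(x,y)>r\big)\,da .$$

**Corollary 2.**

**(a)** *In the Gromov–Hausdorff topology, the LDP holds with rate $\kappa|X|^\alpha$ on real trees and $\infty$ elsewhere.*

**(b)** *Fix $k\ge2$. As $r\to\infty$, the probability that $\mathbf S$ contains $k$ points at mutual distances at least $r$ is $\exp(-(\kappa+o(1))(kr/2)^\alpha)$. Conditionally on this event, $r^{-1}\mathbf S$ converges in probability to the star with $k$ legs of length $1/2$ and uniform mass. In particular,*

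$$\log\mathbf P(\operatorname{diam}\mathbf S\ge r)\sim-\kappa\, r^{d/(d-1)} .$$

**(c)** *Also $\log\mathbf P(\mathbf D(x,y)>r)\sim-\kappa r^\alpha$, and*

$$\lim_{r\to\infty}-\frac1r\log G_\Lambda(r)=d\Big(\frac\kappa{d-1}\Big)^{1/\alpha}\Lambda^{1/d}.$$

**(d)** *The Brownian sphere [LG3, Mi], built from the Brownian snake driven by a standard normalized excursion, satisfies the LDP with speed $\varepsilon^{-4/3}$. Its rate function is $\frac32\int q_X^{-1/3}\,d\mathcal L_X$ on real trees and $\infty$ elsewhere.*

**Previous results.** The Brownian sphere corresponds to $\gamma=\sqrt{8/3}$. In that case the two-point function is explicit [AW, De], and Serlet [Se] proved an LDP for the underlying snake. Ambjørn and Watabiki [AW] argued that the decay rate of the two-point function should in general scale as $\Lambda^{1/d}$, and verified this for pure gravity.

For general $\gamma$, the known estimates include superpolynomial concentration of crossing distances [DDDF, DFGPS] and finiteness of all moments of volumes of metric balls [AFS]. To my knowledge, no stretched exponential bound on $\operatorname{diam}\mathbf S$ was known for $\gamma\ne\sqrt{8/3}$, and no LDP for the metric space was known for any $\gamma$. Our proof does not require the value of $d_\gamma$.

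**Outline.** Section 3 shows that, except with superexponentially small probability, every round annulus of fixed modulus contains a short circuit. The surface then looks like a tree whose edges are long conformal cylinders, and $\kappa$ is defined as the cost of one cylinder. Section 4 proves the upper bound by a union bound over the positions of the cylinders. Section 5 builds cylinders of the same cost by a reflection argument and assembles them into trees. Section 6 concludes.

## 2. Notation and inputs

Put

$$Q=\frac2\gamma+\frac\gamma2,\qquad \xi=\frac\gamma d,\qquad \beta=\frac{Q^2}2-2>0,\qquad N=\varepsilon^{-\alpha}.$$

We write $B(z,r)$ for Euclidean disks, $\mathbb D=B(0,1)$, and $\mathcal A(z,s,t)=\{y:e^{-t}<|y-z|<e^{-s}\}$. For a given length metric, $\Delta(\mathcal A)$ is the distance between the two boundary circles of $\mathcal A$. The Gromov product based at $x_0$ is $(y|z)=\frac12(D(x_0,y)+D(x_0,z)-D(y,z))$.

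Let $h$ be a whole-plane Gaussian free field (GFF), with law $\mathbb P$. Let $h_s(z)$ be its average on $\partial B(z,e^{-s})$, normalized by $h_0(0)=0$. The field $h(z+e^{-s}\cdot)-h_s(z)$ has the law of $h$. Besides standard properties of the GFF, Theorem 1 uses four inputs.

**(I1) Metric and measure** [DS, GM1, GM2]. A field $\psi$ that is a GFF plus a continuous function determines a length metric $D_\psi$ inducing the Euclidean topology. It also determines a non-atomic measure $\mu_\psi$ of full support, which a.s. gives no mass to a fixed circle. Lengths and areas in an open set are determined by the field in that set. Adding a continuous function $f$ multiplies the length element by $e^{\xi f}$ and the area element by $e^{\gamma f}$. For a fixed conformal map $g$, the field $\psi\circ g+Q\log|g'|$ a.s. gives the pulled-back metric and measure. The same holds for anticonformal maps, since the defining approximations commute with complex conjugation.

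**(I2) Moments** [DS], [DFGPS, Proposition 3.1]. For bounded open $U\neq\emptyset$, the area $\mu_h(U)$ has a finite mean and all negative moments. If $U$ is connected and $K_1,K_2\subset U$ are disjoint nondegenerate continua, the infimal $D_h$-length of a path in $U$ from $K_1$ to $K_2$ has all positive moments.

**(I3) Uniform embedding** [AHS, Theorem 1.2]. Let $\phi=h-2Q\log\max(|\cdot|,1)$. Its law is invariant under the coordinate change $z\mapsto1/z$. Hence $D_\phi$ extends to a geodesic metric on $\hat{\mathbb C}$ and $A:=\mu_\phi(\mathbb C)<\infty$. Let $dg$ be Haar measure on the Möbius group. There is $C_0\in(0,\infty)$ such that, for measurable $F\ge0$,

$$\mathbf E\int F(g_*\mathbf D,g_*\boldsymbol\mu)\,dg=C_0\,\mathbb E\big[A^{2Q/\gamma}F(A^{-1/d}D_\phi,A^{-1}\mu_\phi)\big].\tag{1}$$

Indeed, the cited theorem says that the quantum sphere measure, embedded by a Haar-distributed map, is a multiple of the law of $\phi+c$ under $\mathbb P\otimes e^{-2Qc}dc$. Restricting to total area in $[1,2]$ and rescaling to unit area gives (1).

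**(I4) Gaussian Hölder inequality** [CDP, Theorem 1]. Let $(\zeta_1,\dots,\zeta_n)$ be jointly Gaussian centered vectors whose covariance matrix is at most $p$ times its block diagonal part. Then $\mathbb E\prod F_i(\zeta_i)\le\prod\|F_i(\zeta_i)\|_p$ for all measurable $F_i\ge0$.

## 3. Short circuits and the constant $\kappa$

### 3.1 Decoupling

**Lemma 3.** *Let each of $U_1,\dots,U_n$ be an annulus $\mathcal A(z,s,t)$ or a disk $B(z,e^{-s})$. Suppose that no point lies in more than $m$ of the enlarged sets $\mathcal A(z,s-M,t+M)$, respectively $B(z,e^{M-s})$. If $F_i\ge0$ is a function of $h|_{U_i}$ modulo additive constants, then*

$$\mathbb E\prod F_i\le\prod\|F_i\|_p,\qquad p=m\coth M .$$

*Proof.* Let $f\in C_c^\infty(\mathbb C)$. Let $f_i$ equal $f$ on $\overline{U_i}$ and be its harmonic extension on the rest of $\hat{\mathbb C}$. In cylinder coordinates, the harmonic extension of the $j$th Fourier mode to a half-cylinder has energy $|j|$, in suitable units. Any extension of that mode to a collar of length $M$ has energy at least $|j|\tanh(|j|M)$. So the Dirichlet energy of $f_i$ is at most $\coth M$ times the energy of $f$ in the enlarged set, and $\sum\|f_i\|_\nabla^2\le p\|f\|_\nabla^2$.

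For mean-zero test functions $\rho_i$ supported in $U_i$, it follows that

$$\Big(f,\sum\rho_i\Big)=\sum(f_i,\rho_i)\le\sum\|f_i\|_\nabla\operatorname{Var}(h,\rho_i)^{1/2}\le\sqrt p\,\|f\|_\nabla\Big(\sum\operatorname{Var}(h,\rho_i)\Big)^{1/2}.$$

Taking the supremum over $f$ gives $\operatorname{Var}(h,\sum\rho_i)\le p\sum\operatorname{Var}(h,\rho_i)$. Thus (I4) applies when each $F_i$ depends on finitely many test functions. Martingale convergence and Fatou's lemma give the general case. ∎

### 3.2 Circuits

A *circuit* of $B(z,r)$ is a closed curve in $\{r/2<|y-z|<r\}$ that winds once around $z$. Let $\ell(z,r)$ be the infimal length of such a circuit. Disjoint planar continua have nested or disjoint fillings, so:

(∗) Circuits of $B(z,r)$ and $B(z',r')$ intersect if $B(z,r/2)$ meets $B(z',r'/2)$, while $B(z,r/2)\not\subset B(z',r')$ and $B(z',r'/2)\not\subset B(z,r)$. For $r=r'$ this holds when $r/2<|z-z'|<r$.

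For the field $h$, set $Z(z,r)=\ell(z,r)^\alpha\mu_h(B(z,r))^{1-\alpha}$. Adding a constant to $h$ does not change this quantity. So it has the law of $Z:=Z(0,1)$. A circuit can be made from four rectangle crossings, so $Z$ has all moments by (I2).

**Lemma 4.** *There is $c>0$ with $\mathbb Ee^{cZ^2}<\infty$.*

*Proof.* We use length–area averaging to bound $Z$ by copies of itself. For small $r$, take $\lfloor1/(20r)\rfloor$ circles about $0$, with radii in $[0.7,0.8]$ spaced $2r$ apart. On each circle place points with consecutive distances in $(r/2,r)$. Call all these points $y_1,\dots,y_n$. Then $n\asymp r^{-2}$, and the overlap of the disks $B(y_i,er)$ is bounded independently of $r$.

By (∗), the union of circuits of the disks $B(y_i,r)$ along any one circle contains a circuit of $\mathbb D$. Average over the circles and apply Hölder's inequality. With $Z_i=Z(y_i,r)$,

$$\ell(0,1)\le Cr\sum_i\ell(y_i,r)\le Cr\Big(\sum_iZ_i\Big)^{1/\alpha}\Big(\sum_i\mu_h(B(y_i,r))\Big)^{1/d}.$$

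Hence $Z\le Cn^{-\alpha/2}\sum Z_i$. Lemma 3 applies to the $Z_i$ with some exponent $p$, and neither $C$ nor $p$ depends on $r$.

Let $Z_{(1)}\ge\dots\ge Z_{(n)}$ be the order statistics, and let $b_K=\sup_{1\le k\le K}\|Z\|_k/\sqrt k<\infty$, the supremum being over real $k$. Take $n\le k\le K$. For $j\le p$ we have $\|Z_{(j)}\|_k\le n^{1/k}\|Z\|_k\le2\|Z\|_k$. For $j>p$, Lemma 3 gives

$$\mathbb EZ_{(j)}^k\le\sum_{|I|=j}\mathbb E\prod_{i\in I}Z_i^{k/j}\le2^n\|Z\|_{pk/j}^k .$$

In both cases $\|Z_{(j)}\|_k\le2b_K\sqrt{pk/j}$. Summing over $j$,

$$\|Z\|_k\le4C\sqrt p\;n^{(1-\alpha)/2}\,b_K\sqrt k .$$

Since $\alpha>1$, we can fix $r$ so that the right side is at most $b_K\sqrt k/2$. Then $b_K\le b_n$ for all $K\ge n$. Thus $\|Z\|_k=O(\sqrt k)$, which proves the lemma. ∎

### 3.3 The surface is close to a tree

Let $D$ be a geodesic metric on $\hat{\mathbb C}$ inducing the usual topology. Define

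$$w_D(z,r)=\min_{\sigma\in\hat{\mathbb C}}\ \sup_\Gamma D(\sigma,\Gamma),\qquad \omega(D)=\sup_{g\text{ Möbius}}w_{g_*D}(0,1/10),$$

where $\Gamma$ ranges over paths in $\overline B(z,r)$ of Euclidean diameter at least $r/10$. The quantity $\omega(D)$ is Möbius invariant, and $w_D(z,r)\le\omega(D)$ for all $z,r$.

Let $L_D(z,r)$ be the sum of $\ell(y,r/50)$ over $y\in(z+\frac{3r}{250}\mathbb Z^2)\cap B(z,4r)$. By (∗), the corresponding circuits have a connected union. This union lies in $B(z,5r)$ and meets every path in $\overline B(z,3r)$ of diameter at least $r/20$. Consequently, if a Möbius map $g$ is 2-bi-Lipschitz on $\overline B(z,r)$ and $|z'-g(z)|\le r$, then

$$w_D(z,r)\le L_{g_*D}(z',r).\tag{2}$$

Fix a neighborhood $V$ of the identity whose elements are 2-bi-Lipschitz on $\overline{\mathbb D}$ and satisfy $|g(0)|\le1/100$.

**Lemma 5.** *For $x\ge1$, we have $\mathbf P(\omega(\mathbf D)>x)\le Ce^{-cx^{2\alpha}}$.*

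*Proof.* If $\omega(\mathbf D)>x$, then by (2) we have $L_{g_*\mathbf D}(0,1/10)>x$ for all $g$ in some translate $Vg_0$. Haar measure is bi-invariant. So, with $L=L_{D_\phi}(0,1/10)$, formula (1) bounds the probability by

$$C\,\mathbb E[A^{2Q/\gamma};L>xA^{1/d}]\le C\,\mathbb E[L^{2Q/\xi};L>xA^{1/d}].$$

Recall that $\phi=h$ in $\mathbb D$. On the last event, one of a fixed number of copies of $Z$ exceeds $cx^\alpha$. Conclude by Cauchy–Schwarz, (I2) and Lemma 4. ∎

For $z\in\mathbb C$, let $f_z(s)=D(\infty,\partial B(z,e^{-s}))$. This function increases continuously from $0$ to $D(\infty,z)$ as $s$ runs over $\mathbb R$.

**Lemma 6.** *With $\omega=\omega(D)$ and Gromov products based at $\infty$:*

1. $f_z(s+1)-f_z(s)\le2w_D(z,2e^{-s})\le2\omega$;
2. $\Delta(\mathcal A(z,s,t))\ge f_z(t)-f_z(s)-2\omega$ *for* $t\ge s+1$;
3. $|(y|z)-f_z(s)|\le3\omega$ *if* $|y-z|=e^{-s}$;
4. $(x|y)\ge\min\{(x|z),(y|z)\}-8\omega$.

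*By Möbius invariance, the last inequality holds for every base point.*

*Proof.* Let $\sigma$ attain $w=w_D(z,2e^{-s})$. The circles about $z$ of radii $e^{-s}$ and $e^{-s-1}$ pass within $w$ of $\sigma$. So does every path from $\infty$ to the first of them. Therefore

$$D(\infty,\sigma)-w\le f_z(s)\le f_z(s+1)\le D(\infty,\sigma)+w,$$

which gives part 1. Any crossing of $\mathcal A(z,s,t)$ also passes within $w$ of $\sigma$. So $f_z(t)$ is at most $D(\infty,\sigma)+w$ plus the length of the crossing, which gives part 2.

If $|y-z|=e^{-s}$, geodesics between any two of $y,z,\infty$ pass within $w$ of $\sigma$. Hence $D(\infty,\sigma)-2w\le(y|z)\le D(\infty,\sigma)+w$, which gives part 3.

For part 4, assume by symmetry that $|x-y|\le2|x-z|$, and apply parts 1 and 3 to $f_x$. ∎

### 3.4 The cost of a cylinder

For $t-s\ge3$, define the *score* of an annulus by

$$Y(\mathcal A(z,s,t))=\Delta(\mathcal A(z,s+1,t-1))^\alpha\,\mu(\mathcal A(z,s,t))^{1-\alpha}.\tag{3}$$

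Adding a constant to the field does not change it. For integers $t\ge3$, let $Y_t$ be the score of $\mathcal A(0,0,t)$ for the field $h-Q\log|\cdot|$. In cylinder coordinates this field is a GFF without drift. Define

$$\kappa=\sup\Big\{\lambda\ge0:\ \sup_{t\ge3}e^{-\beta t}\,\mathbb Ee^{\lambda Y_t}<\infty\Big\}.\tag{4}$$

The factor $e^{-\beta t}$ will arise as the product of $e^{-Q^2t/2}$, the cost of removing the drift, and $e^{2t}$, the number of positions for the inner end of the cylinder.

**Lemma 7.** $\kappa>0$.

*Proof.* Let $y_j=e^{-1}(0.93)^j$, from $j=0$ up to the first index with $y_j\le e^{-(t-1)}$. The $O(t)$ disks $B(y_j,y_j/10)$ lie in $\mathcal A(0,0,t)$. Their enlargements by a factor $e$ have bounded overlap, and $\log|\cdot|$ has bounded oscillation on each disk.

By (∗), their circuits form a connected set crossing $\mathcal A(0,1,t-1)$. Hölder's inequality gives $Y_t\le C\sum_jZ(y_j,y_j/10)$. Lemmas 3 and 4 then give $\mathbb Ee^{Y_t}\le e^{Ct}$. By Jensen's inequality, $\mathbb Ee^{\lambda Y_t}\le e^{\lambda Ct}\le e^{\beta t}$ for small $\lambda>0$. ∎

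Finiteness of $\kappa$ is proved in Lemma 11, independently of Section 4.

## 4. The upper bound

A *frame* in $X\in\mathbb M$, of size $(k,n)$ with $k,n\ge1$ and of margin $\eta>0$, consists of points $x_0,\dots,x_k$ and $n$ intervals $I_e=[a_e,b_e]$. Each interval has an index $i(e)\in\{1,\dots,k\}$. With Gromov products based at $x_0$, we require:

- **(F1)** $\eta<(x_i|x_j)<(x_i|x_i)-\eta$ for distinct $i,j\ge1$.
- **(F2)** For $i=i(e)$, the interval $I_e$ has length greater than $\eta$ and lies between $\max_{0\le j<i}(x_i|x_j)$ and $(x_i|x_i)$. It is at distance greater than $\eta$ from every $(x_i|x_j)$, $0\le j\le k$, and from the other intervals of index $i$.

In a tree, a frame is a family of disjoint segments inside the edges of a subtree with leaves $x_0,\dots,x_k$. The *value* of a frame is

$$\sum_e(b_e-a_e)^\alpha m_e^{1-\alpha},\qquad m_e=\mu\{y:(y|x_{i(e)})\in I_e\}.$$

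Let $\mathcal O(k,n,\eta,v)$ be the set of spaces having such a frame of value greater than $v$. It is open in $\mathbb M$, because the conditions are strict and the masses $m_e$ are upper semicontinuous.

**Proposition 8.** $\displaystyle\limsup_{\varepsilon\to0}N^{-1}\log\mathbf P(\varepsilon\mathbf S\in\mathcal O(k,n,\eta,v))\le-\kappa v.$

*Proof.* Put $R=1/\varepsilon$ and $\delta=R^{3/4}$. By Lemma 5 we may assume $\omega(\mathbf D)\le\delta$, at a cost of $Ce^{-cN^{3/2}}$ in probability. We fix a large number $M$, to be chosen in Step 4.

**Step 1: configurations.** A *configuration* $\mathcal C$ consists of integers $t_1,\dots,t_k>3$, points $z_i\in\frac1{100}e^{-t_i}\mathbb Z^2$, and $n$ annuli $\mathcal A_e=\mathcal A(z_{i(e)},s_e,s_e')$ with integers $s_e'\ge s_e+3$. Write

$$s_{ij}=-\log|z_i-z_j|,\qquad\tau_1=3,\qquad\tau_i=\max_{1\le j<i}s_{ij}\ \ (i\ge2),\qquad\Theta=\sum_{i=1}^k(t_i-\tau_i).$$

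We require:

- **(C1)** $|z_1|\le1/10$, and $3+M<s_{ij}<t_i-M$ for $i\ne j$.
- **(C2)** For each $i$, the intervals $[s_e-M,s_e'+M]$ with $i(e)=i$ are disjoint, lie in $(\tau_i,t_i)$, and contain no $s_{ij}$.

There are at most $Cm^Ce^{2m}$ configurations with $\Theta\in(m-1,m]$. Indeed, for $i\ge2$ we have $\tau_i<t_j$ for some $j<i$, so by induction every $t_i\le3+\Theta$. This leaves polynomially many choices for the integers and for the $\lfloor\tau_i\rfloor$. Given these and $z_1,\dots,z_{i-1}$, there are at most $Ce^{2(t_i-\tau_i)}$ choices for $z_i$.

For a metric and a measure of total mass $A$ on $\hat{\mathbb C}$, put $L_0=L(z_1,2e^{-3})$ and $L_i=L(z_i,2e^{-t_i})$ for $i\geq1$. Define

$$E_{\mathcal C}=\Big\{\sum_eY(\mathcal A_e)\ge v_NN\Big\}\cap\bigcap_{i=0}^k\big\{L_i\ge\Theta^{-2}A^{1/d}\big\},\qquad v_N=\Big(1-\frac{26\delta}{\eta R}\Big)^\alpha v .$$

Note that $v_N\to v$, and that all the annuli and circuits involved lie in $\mathbb D$.

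**Step 2: from frames to configurations.** We claim that, for small $\varepsilon$,

$$\mathbf P(\varepsilon\mathbf S\in\mathcal O,\ \omega\le\delta)\le C\sum_{\mathcal C}\mathbb E[A^{2Q/\gamma};E_{\mathcal C}].\tag{5}$$

By (1), it suffices to find on the left-hand event an embedding of $\mathbf S$ such that $g_*\mathbf S\in\bigcup_{\mathcal C}E_{\mathcal C}$ for every $g\in V$.

On that event, $\mathbf S$ has a frame of margin $\eta R$ and value greater than $vN$. Embed it with $x_0=\infty$ and $x_1=0$, and write $f_i=f_{x_i}$.

Choose $s^*$ with $f_1(s^*)=\eta R/2$. Since $2\sum j^{-2}<4<\eta R/2$, Lemma 6(1) gives an integer $j_0\ge1$ with $w_{\mathbf D}(0,2e^{-(s^*-j_0)})\ge j_0^{-2}$. Dilate the embedding so that $s^*-j_0=3$.

Similarly, let $s_i^*$ be the first integer with $f_i(s_i^*)\ge(x_i|x_i)-\eta R/2$. Then $f_i$ increases by more than $4$ after $s_i^*+1$. So there is an integer $j_i\ge1$ such that $t_i:=s_i^*+j_i$ satisfies $w_{\mathbf D}(x_i,2e^{-t_i})\ge j_i^{-2}$.

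For each $e$, with $i=i(e)$, choose integers $s_e,s_e'$ such that

$$f_i(s_e)\in[a_e+6\delta,a_e+8\delta],\qquad f_i(s_e')\in[b_e-8\delta,b_e-6\delta].$$

Lemma 6 gives

$$\boldsymbol\mu(\mathcal A(x_i,s_e-1,s_e'+1))\le m_e,\qquad\Delta(\mathcal A(x_i,s_e+2,s_e'-2))\ge b_e-a_e-26\delta.\tag{6}$$

By Lemma 6(1), two scales at which $f_i$ differs by at least $\eta R/4$ are at least $\eta R/(8\delta)-1$ apart, and this tends to infinity. Together with (F1), (F2) and Lemma 6(3), this shows that for small $\varepsilon$ the points $x_i$ satisfy (C1) and (C2) with $M+1$ in place of $M$. For the lower bound on $s_{ij}$ when $i,j\ge2$, use $|x_i-x_j|\le|x_i|+|x_j|$.

Now take $g\in V$, and let $z_i$ be a point of $\frac1{100}e^{-t_i}\mathbb Z^2$ nearest to $g(x_i)$. Each $s_{ij}$ changes by less than $1$, so we obtain a configuration $\mathcal C$.

For $3\le s\le t_i$, the map $g$ sends $\partial B(x_i,e^{-s})$ to a circle in $\mathcal A(z_i,s-1,s+1)$ surrounding $z_i$. So (6) shows that $\sum_eY(\mathcal A_e)\ge v_NN$ for $g_*\mathbf S$. Moreover $j_0\le t_1-\tau_1$ and $j_i\le t_i-\tau_i$, so (2) gives $L_i\ge\Theta^{-2}$ for $0\le i\le k$. This proves (5).

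**Step 3: a change of measure.** From now on, constants do not depend on $\mathcal C$ or $\varepsilon$. On $E_{\mathcal C}$ we have $k+1$ upper bounds $A\le(\Theta^2L_i)^d$. We also have the $k-1$ trivial lower bounds $A\ge\mu_h(B(z_i,e^{-\tau_i}))$, $i\ge2$. Since $(k+1)-(k-1)=2$,

$$A^{2Q/\gamma}\le\Theta^C\prod_{i=0}^kL_i^{Q/\xi}\prod_{i=2}^k\mu_h(B(z_i,e^{-\tau_i}))^{-Q/\gamma}=\Theta^C\,W\,e^{Q\mathcal G-Q^2\Theta},\tag{7}$$

where $\mathcal G=\sum_{i=1}^k\mathcal G_i$ and $\mathcal G_i=h_{t_i}(z_i)-h_{\tau_i}(z_i)$. The equality defines $W$.

By scaling, $W$ is the product of $L_0^{Q/\xi}e^{Q(h_3(z_1)-3Q)}$, of $k$ copies of $L_{D_h}(0,2)^{Q/\xi}$, and of $k-1$ copies of $\mu_h(\mathbb D)^{-Q/\gamma}$. By (I2) and Hölder's inequality, each positive moment of $W$ is bounded uniformly in $\mathcal C$.

The covariance of $\mathcal G_i$ with $h(y)$ is

$$\Phi_i(y)=\big(\min\{-\log|y-z_i|,\,t_i\}-\tau_i\big)_+ .$$

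In particular $\operatorname{Var}\mathcal G_i=t_i-\tau_i$. For $j<i$, the covariance of $\mathcal G_i$ and $\mathcal G_j$ is the difference of the averages of $\Phi_j$ on two circles about $z_i$, of radii at most $|z_i-z_j|$. It is bounded by an absolute constant, because

$$|\Phi_j(y)-\Phi_j(z_i)|\le\Big|\log\frac{|y-z_j|}{|z_i-z_j|}\Big| .$$

Hence $\operatorname{Var}\mathcal G=\Theta+O(1)$.

Let $\Xi=e^{Q\mathcal G}/\mathbb Ee^{Q\mathcal G}$ and $\widetilde{\mathbb P}=\Xi\,\mathbb P$. For $\theta\in(0,1)$,

$$\mathbb E[W\Xi;E_{\mathcal C}]\le\mathbb E[W^{1/\theta}\Xi]^\theta\,\widetilde{\mathbb P}(E_{\mathcal C})^{1-\theta},\qquad\mathbb E[W^{1/\theta}\Xi]\le C_\theta\|\Xi\|_2\le C_\theta e^{Q^2\Theta/2}.$$

With (7), this gives

$$\mathbb E[A^{2Q/\gamma};E_{\mathcal C}]\le C_\theta\,\Theta^C\big(e^{-Q^2\Theta/2}\,\widetilde{\mathbb P}(E_{\mathcal C})\big)^{1-\theta}.\tag{8}$$

**Step 4: the cylinders decouple.** Under $\widetilde{\mathbb P}$ the field has the law of $h+Q\sum_j\Phi_j$. Consider $\mathcal A_e$ with $i(e)=i$. There, $\Phi_i=-\log|\cdot-z_i|-\tau_i$. For $j\ne i$, condition (C2) leaves two cases.

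- If $s_{ij}<s_e-M$, then $\Phi_j$ has oscillation $O(e^{-M})$ on $\mathcal A_e$.
- If $s_{ij}>s_e'+M$, then $j>i$, so $\tau_j\ge s_{ij}$, and $\Phi_j$ vanishes on $\mathcal A_e$.

So the score of $\mathcal A_e$ for the shifted field is at most $\exp(C_1e^{-M})Y_e^0$. Here $C_1$ depends only on $k$ and $\gamma$, and $Y_e^0$ is the score for $h-Q\log|\cdot-z_i|$, which has the law of $Y_{s_e'-s_e}$.

The annuli $\mathcal A_e$, enlarged by $M-2$, are disjoint. For equal indices this is (C2). For $j>i$, an enlarged annulus of index $j$ lies in $B(z_j,e^{-2}|z_i-z_j|)$. On that disk, $-\log|\cdot-z_i|$ is within $1$ of $s_{ij}$, so (C2) applies again.

Fix $0<\lambda<\lambda'<\kappa$. Put $\lambda_1=\lambda\exp(C_1e^{-M})$ and $p=\coth(M-2)$, and choose $M$ so large that $p\lambda_1<\lambda'$. Since $\sum_e(s_e'-s_e)\le\Theta$, Lemma 3, Jensen's inequality and (4) give

$$\widetilde{\mathbb P}(E_{\mathcal C})\le e^{-\lambda v_NN}\prod_e\big(\mathbb Ee^{\lambda'Y_e^0}\big)^{\lambda_1/\lambda'}\le Ce^{-\lambda v_NN+\beta'\Theta},\qquad\beta'=\beta\lambda_1/\lambda'<\beta .$$

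For small $\theta$ we have $(1-\theta)(Q^2/2-\beta')>2$. By (8) and the count in Step 1, the sum in (5) then converges and is at most $Ce^{-(1-\theta)\lambda v_NN}$. Let $\varepsilon\to0$, then $\theta\downarrow0$, then $\lambda\uparrow\kappa$. ∎

Define the lower semicontinuous function

$$J(X)=-\inf_{O\ni X\text{ open}}\ \limsup_{\varepsilon\to0}N^{-1}\log\mathbf P(\varepsilon\mathbf S\in O).$$

**Proposition 9.** *The laws of $\varepsilon\mathbf S$ are exponentially tight at speed $N$. Hence $J$ has compact level sets, and the large deviation upper bound holds for all closed sets with rate $J$. Moreover $J\ge\kappa\mathcal E$.*

*Proof.* **Tightness.** A space of diameter greater than $K\ge10$ has a frame of margin $1$ with the single interval $[2,K-2]$. Its value is at least $(K-4)^\alpha$. By Proposition 8 and Lemma 5, for given $\eta>0$ we may therefore assume

$$\operatorname{diam}(\varepsilon\mathbf S)\le K,\qquad8\varepsilon\omega(\mathbf D)\le\eta,$$

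outside an event whose exponential decay rate tends to infinity with $K$.

Suppose $\varepsilon\mathbf S$ has more than $1+k(K/\eta+1)$ points at mutual distances at least $20\eta$. Let $x_0,y$ realize the diameter. By the pigeonhole principle, we can select $x_1,\dots,x_k$ among these points whose distances to $x_0$ are at least $10\eta$ and differ by at most $\eta$.

For $i\ne j$ we then have $(x_i|x_j)<(x_i|x_i)-9\eta$. Also $(x_i|y)\ge5\eta$, so $(x_i|x_j)\ge4\eta$ by Lemma 6(4). The intervals $[(x_i|x_i)-4\eta,(x_i|x_i)-2\eta]$ thus form a frame of margin $\eta$ and value at least $k(2\eta)^\alpha$.

Taking $K$ and then $k$ large, we find for any $a>0$ and integer $j\ge1$ a number $m_j$ such that

$$\mathbf P(\varepsilon\mathbf S\text{ has $m_j$ points at mutual distances}\ge1/j)\le e^{-(a+j)N}$$

for all small $\varepsilon$. Since $\mathbf S$ is compact, increasing $m_j$ makes this true for all $\varepsilon\le1$. A union bound over $j$ and Gromov's compactness criterion for geodesic spaces give exponential tightness.

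**Spaces that are not trees.** Geodesic spaces form a closed set, so $J=\infty$ outside it. If $X$ is geodesic but not a real tree, it is not $0$-hyperbolic. By Lemma 6(4), $\varepsilon\mathbf S$ can then be close to $X$ only if $\varepsilon\omega(\mathbf D)\ge c$ for some $c=c(X)>0$. Lemma 5 gives $J(X)=\infty$.

**Trees.** Let $X$ be a real tree and $0<v<\mathcal E(X)$. Choose a subtree with finitely many leaves $x_0,\dots,x_k$, and finitely many disjoint closed segments in its open edges, on whose union $\int q_X^{1-\alpha}d\mathcal L_X>v$.

The image of $\mu$ under $y\mapsto(y|x_i)$ is the restriction of $\mu$ to $[x_0,x_i]$ plus countably many atoms. Its absolutely continuous part therefore has density $q_X$. Subdivide the segments into intervals $I_e$. By Lebesgue's differentiation theorem and Fatou's lemma, $\sum_e|I_e|(m_e/|I_e|)^{1-\alpha}>v$ for a fine enough subdivision.

Shrinking the intervals slightly gives a frame of positive margin and value greater than $v$. Proposition 8 yields $J(X)\ge\kappa v$. ∎

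## 5. The lower bound

### 5.1 Markov structure

For a harmonic function $u$ on $\mathbb D$, let $P_u$ be the law of $u$ plus a zero-boundary GFF. For a field $\psi$ and a disk $B=\overline B(z,r)$, let $\psi^B=\psi(z+r\,\cdot)+Q\log r$. The *state* of $B$ is the harmonic extension to $\mathbb D$ of the values of $\psi^B$ on the unit circle.

Let $\pi$ be the $\sigma$-finite law of the state of $\overline{\mathbb D}$ for $h+c$, where $c$ is distributed by Lebesgue measure. Under $\pi$, the value $u(0)$ is distributed by Lebesgue measure. We use three standard facts.

**(M1)** Under $P_u$, given the field outside disjoint closed disks $B_j\subset\mathbb D$ with states $u_j$, the fields $\psi^{B_j}|_{\mathbb D}$ are independent with laws $P_{u_j}$.

**(M2)** Under any $P_u$, the law of the state of a closed disk $B\subset\mathbb D$ is equivalent to $\pi$. Indeed, by the Cameron–Martin theorem all the $P_u$ are equivalent on a neighborhood of $B$. So they are equivalent there to $\int P_u\,\pi(du)$. This is the law of $h+c$, which is invariant under $\psi\mapsto\psi^B$.

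**(M3)** Let $U_s$ be the state of $\overline B(0,e^{-s})$, and let $\mathsf m$ be the law of $h+c-Q\log|\cdot|$. Under $\mathsf m$, the process $U_s(0)$ is a Brownian motion started from Lebesgue measure. The other Fourier modes are independent stationary Ornstein–Uhlenbeck processes. So $U$ is a stationary reversible Markov process with invariant measure $\pi$. It determines the field, and time reversal is the coordinate change by reflection in a circle. By Girsanov's theorem, the law of $(U_s)_{0\le s\le t}$ under $\int P_u\,\pi(du)$ has density

$$\exp\big(-Q(U_t(0)-U_0(0))-Q^2t/2\big)$$

with respect to its law under $\mathsf m$.

### 5.2 Concatenating blocks

Given an integer $t\ge3$ and numbers $y,K,\theta>0$, define the *block event*

$$E=\big\{\mu(\mathcal A(0,0,t))\in[1,1+\theta],\quad\Delta(\mathcal A(0,0,t))\ge y^{1/\alpha},\quad|U_0(0)|\le K,\quad|U_t(0)|\le K\big\}.$$

We have $\mathsf m(E)\le2K$; assume $\mathsf m(E)>0$. By (I1), $E$ is invariant under time reversal up to null sets. So $U_0$ and $U_t$ have the same law $\nu\ll\pi$ under $\mathsf m(\cdot\mid E)$.

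Let $E_n$ be the event that $E$ occurs for each of the shifted processes $(U_{jt+s})_{0\le s\le t}$, $0\le j<n$. Put $\rho=\mathsf m(E)/(1+2K)^4$.

**Lemma 10.** *If $S_0,S_1$ are sets of states with $\nu(S_0),\nu(S_1)\ge3/4$, then*

$$\mathsf m(E_n,\ U_0\in S_0,\ U_{nt}\in S_1)\ge\rho^n/4 .$$

*Proof.* We adapt the entropy proof of the Blakley–Roy inequality. Let $\chi=d\nu/d\pi$, so that $\chi(u)=\mathsf m(E\mid U_0=u)/\mathsf m(E)$.

Define a probability measure $\mathsf q$ as follows. Sample $U_0$ from $\nu$. Then sample $n$ successive blocks, each from the law of the Markov process started at the current state and conditioned on $E$. Under $\mathsf q$ every $U_{jt}$ has law $\nu$, and

$$\frac{d\mathsf q}{d\mathsf m}=\mathbf 1_{E_n}\,\mathsf m(E)^{-n}\prod_{j=1}^{n-1}\chi(U_{jt})^{-1}.$$

Since $\pi(\chi>0)\le2K$, Jensen's inequality gives $\int\log(1+1/\chi)\,d\nu\le\log(1+2K)$. By Markov's inequality, $d\mathsf q/d\mathsf m\le\rho^{-n}$ with $\mathsf q$-probability at least $3/4$. This bound and both endpoint conditions hold together with $\mathsf q$-probability at least $1/4$. ∎

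**Lemma 11.** *We have $\kappa<\infty$. For every $\lambda>\kappa$ and $\theta\in(0,1)$, there are $t,y,K$ such that*

$$\rho\,e^{-\beta t}\ge e^{-\lambda y}.\tag{9}$$

*Proof.* Take $t=3$, $\theta=1$, and any $y,K$ with $\mathsf m(E)>0$. On $E_n$, for $n\ge3$, the score of $\mathcal A(0,0,3n)$ is at least $(n-2)^\alpha y(2n)^{1-\alpha}\ge cn$. Lemma 10 gives $2K\,\mathbb P(Y_{3n}\ge cn)\ge\rho^n/4$. Hence $\kappa<\infty$.

Now fix $\lambda'\in(\kappa,\lambda)$. There are pairs $(t,y)$, with $y$ arbitrarily large, such that

$$\mathbb P(Y_t\ge y)>e^{\beta t-\lambda'y}.$$

Otherwise, integrating the tail would show that every exponent below $\lambda'$ is admissible in (4). For these pairs $t\le\lambda'y/\beta$.

Let $A_t$ be the area of $\mathcal A(0,0,t)$ for $h-Q\log|\cdot|$. By (I2), $\mathbb EA_t+\mathbb EA_t^{-1}\le e^{Ct}$. So the probability that $|\log A_t|>y^2$ or $|h_t(0)|>y^2$ is at most $e^{Ct-y^2}$. For large $y$ this is less than $\frac12e^{\beta t-\lambda'y}$.

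Put $K=y^2+(y^2+1)/\gamma$, and integrate over the constants $c$ with $e^{\gamma c}A_t\in[1,1+\theta]$. We obtain

$$\mathsf m(E)\ge\frac{\log(1+\theta)}{2\gamma}\,e^{\beta t-\lambda'y}.$$

Since $K$ is polynomial in $y$, (9) holds for large $y$. ∎

### 5.3 Building a tree

A *simple tree* $T$ is a finite rooted tree with edge lengths $l_e>0$, carrying a measure $\mu_T$ of constant density $q_e>0$ on each edge. Thus $\mathcal E(T)=\sum_el_eq_e^{1-\alpha}$.

If $\mu_T$ has total mass one and $\theta\ge0$, let $\mathcal F_\theta(T)$ be the set of $X\in\mathbb M$ admitting a $(1+2\theta)$-Lipschitz map $\varphi:X\to T$ such that $\varphi_*\mu$ is within Prokhorov distance $2\theta$ of $\mu_T$.

**Proposition 12.** *For $\theta\in(0,1)$,*

$$\liminf_{\varepsilon\to0}N^{-1}\log\mathbf P(\varepsilon\mathbf S\in\mathcal F_\theta(T))\ge-\kappa\mathcal E(T).$$

*Proof.* Fix $\lambda>\kappa$ and a block satisfying (9). For each edge put

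$$a_e=yq_e^\alpha,\qquad b_e=yq_e^{\alpha-1},\qquad n_e=\lceil Nl_e/b_e\rceil .$$

Adding $\gamma^{-1}\log a_e$ to the field preserves $\mathsf m$ and $\pi$. It turns a block into an annulus with area in $[a_e,(1+\theta)a_e]$ and $\Delta\ge b_e$. Call a round annulus an *$e$-annulus* if it has these two properties and its boundary carries no mass.

**Step 1: the events.** For simple trees of arbitrary total mass, we define events $\mathcal B_N(T)$ for a field $\psi$ on $\mathbb D$, by induction on the number of edges.

1. If $T$ is a point, $\mathcal B_N(T)=\{\mu(\mathbb D)\le\sqrt N\}$.

2. If the root has degree at least two, split $T$ there into trees $T_j$ with root degree one, and fix disjoint closed disks $B_j\subset\mathbb D$. Require $\mu(\mathbb D\setminus\bigcup B_j)\le\sqrt N$ and $\psi^{B_j}\in\mathcal B_N(T_j)$ for all $j$.

3. Suppose the root has a single edge $e$, followed by a tree $T'$. Write $n=n_e$. Call $z\in B(0,1/100)$ *good* if
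   - $\mu(\mathbb D\setminus\overline B(z,e^{-1}))\le\sqrt N$,
   - $\mathcal A(z,1+(j-1)t,1+jt)$ is an $e$-annulus for $1\le j\le n$, and
   - $\psi^B\in\mathcal B_N(T')$ for $B=\overline B(z,e^{-1-nt})$.

   Require the set of good points to have positive Lebesgue measure.

By (I1) and Fubini's theorem, a.s. on $\mathcal B_N(T)$ the disk contains disjoint round annuli nested according to $T$, with $n_e$ consecutive $e$-annuli for each edge $e$. The rest of the disk has area $O(\sqrt N)$.

**Step 2: their probability.** Call $u$ *regular* if $\mu(\mathbb D)<\infty$ holds $P_u$-a.s. Then $\pi$-almost every state is regular. We claim that, for every regular $u$,

$$\liminf_{N\to\infty}N^{-1}\log P_u(\mathcal B_N(T))\ge-\lambda\mathcal E(T).\tag{10}$$

We use the following consequence of Fatou's lemma. If $\liminf N^{-1}\log f_N\ge-b$ almost everywhere for a nonzero measure, then $\liminf N^{-1}\log\int f_N\ge-b$.

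Case 1 is immediate. In case 2, the states of the $B_j$ are a.s. regular by (M2). So (10) follows from (M1), the induction hypothesis and Fatou's lemma.

In case 3, fix $z$ and $\zeta>0$. Consider the law of the state of $\overline B(z,e^{-1})$, restricted to the event that the area outside this disk is at most $\sqrt N$. Let $p_N$ be its density with respect to $\pi$. By (M2) and regularity, $p_N$ increases to a function that is positive almost everywhere. Put

$$S_0=\{p_N\ge1/N\},\qquad S_1=\big\{u':P_{u'}(\mathcal B_N(T'))\ge e^{-(\lambda\mathcal E(T')+\zeta)N}\big\}.$$

Let $\nu_e\ll\pi$ be the translate of $\nu$ by $\gamma^{-1}\log a_e$. Then $\nu_e(S_0)\to1$, and $\nu_e(S_1)\to1$ by the induction hypothesis. So for large $N$, (M1), (M3) and the translated Lemma 10 give

$$P_u(z\text{ is good})\ge\frac1{4N}\,e^{-2QK}\,e^{-Q^2nt/2}\rho^n\,e^{-(\lambda\mathcal E(T')+\zeta)N}.\tag{11}$$

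Next we show that good points lie very close together. Let $z,z'$ be distinct good points, and suppose that $s=-\log|z-z'|$, which exceeds $3$, is at most $(n-5)t$. The disk $B(z',e^{-s-1})$ contains the last five annuli around $z'$, so its area is at least $5a_e$. It also lies in $\mathcal A(z,s-1,s+1)$, which is covered by the closures of two annuli around $z$. So its area is at most $4a_e$, a contradiction.

The set of good points therefore has Lebesgue measure at most $Ce^{-2nt}$, and

$$P_u(\mathcal B_N(T))\ge c\,e^{2nt}\int_{B(0,1/100)}P_u(z\text{ is good})\,dz .$$

By (9),

$$e^{2nt}e^{-Q^2nt/2}\rho^n=(\rho e^{-\beta t})^n\ge e^{-\lambda yn},\qquad yn=Nl_eq_e^{1-\alpha}+O(1).$$

Now (11) and Fatou's lemma give (10), on letting $\zeta\downarrow0$.

**Step 3: return to the sphere.** Fix three disjoint closed disks $B_1,B_2,B_3$ outside $\overline{\mathbb D}$. For distinct points $y_1,y_2,y_3$, the Haar measure of $\{g:g(y_i)\in B_i\text{ for all }i\}$ is positive, finite, and independent of the points. Hence (1) gives

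$$\mathbf P(\varepsilon\mathbf S\in\mathcal F_\theta(T))=C\,\mathbb E\Big[A^{2Q/\gamma-3}\prod_{i=1}^3\mu_\phi(B_i);\ \big(\hat{\mathbb C},\varepsilon A^{-1/d}D_\phi,A^{-1}\mu_\phi\big)\in\mathcal F_\theta(T)\Big].\tag{12}$$

Given $\phi$ outside $\mathbb D$, its law in $\mathbb D$ is $P_u$ for an a.s. regular $u$. Consider the event

$$\{\phi|_{\mathbb D}\in\mathcal B_N(T)\}\cap\{\mu_\phi(\mathbb C\setminus\mathbb D)\le\sqrt N\}\cap\{\min_i\mu_\phi(B_i)\ge1/N\}.$$

By (10) and Fatou's lemma, it has probability at least $e^{-(\lambda\mathcal E(T)+o(1))N}$. Since $\sum_el_eq_e=1$, on this event

$$N\le A\le(1+\theta)N+O(\sqrt N).$$

So the weight in (12) is at least a fixed power of $N$.

Divide each edge $e$ into $n_e$ equal segments. Map the $j$th $e$-annulus to the $j$th segment, sending a point $x$ to position

$$\min\{N^{-1}D_\phi(x,\text{outer circle}),\ l_e/n_e\}.$$

The inner circle goes to the far end of the segment, because $b_e/N\ge l_e/n_e$. Map the remaining regions to the corresponding vertices. The resulting map $\varphi$ is continuous, and is $N^{-1}$-Lipschitz for $D_\phi$ on each of finitely many closed pieces. Since $D_\phi$ is geodesic, $\varphi$ is $N^{-1}$-Lipschitz globally.

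For the metric $\varepsilon A^{-1/d}D_\phi$, the Lipschitz constant is thus at most $(A/N)^{1/d}\le1+2\theta$ for large $N$. Each annulus has normalized area at least $N/A$ times the $\mu_T$-mass of its segment, and the segments have length $O(1/N)$. So the rescaled surface lies in $\mathcal F_\theta(T)$ for large $N$. Let $\lambda\downarrow\kappa$. ∎

## 6. Proofs of the main results

The upper bound will show that a surface in $\mathcal F_\theta(T)$ is very likely to be close to $T$ itself. This rests on a rigidity statement.

**Lemma 13.** *Let $T$ be a simple tree of mass one. If $X\in\mathcal F_0(T)$ and $\mathcal E(X)\le\mathcal E(T)$, then $X=T$ in $\mathbb M$.*

*Proof.* The space $X$ is a tree of finite length, with a 1-Lipschitz map $\varphi:X\to T$ such that $\varphi_*\mu=\mu_T$. This map is onto. The non-leaves of $X$ form a connected dense set, so their image contains all non-leaves of $T$. Since $\varphi$ does not increase Hausdorff measure, $\varphi_*\mathcal L_X\ge\mathcal L_T$.

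Let $f=q_T^{1-\alpha}$, with arbitrary positive values at the vertices. Then $\int f\,d\mathcal L_T=\int f^d\,d\mu_T=\mathcal E(T)$. Young's inequality gives

$$q_X^{1-\alpha}\ge\alpha\,f\circ\varphi-(\alpha-1)(f\circ\varphi)^d\,q_X .$$

Integrating against $\mathcal L_X$,

$$\mathcal E(X)\ge\mathcal E(T)+\alpha(\min f)\,(|X|-|T|).$$

Thus $|X|=|T|$.

For a segment $I=[x,x']$ of $X$, we have $|T|\le\mathcal L_T(\varphi(I))+\mathcal L_X(X\setminus I)$. So $\mathcal L_T(\varphi(I))\ge D(x,x')$. The path $\varphi|_I$ has length at most $D(x,x')$, and it covers almost every point of $\varphi(I)\setminus[\varphi(x),\varphi(x')]$ at least twice. Hence

$$D(x,x')\ge2\mathcal L_T(\varphi(I))-D_T(\varphi(x),\varphi(x')).$$

It follows that $D_T(\varphi(x),\varphi(x'))\ge D(x,x')$, so $\varphi$ is an isometry. ∎

**Proof of Theorem 1.** Lemmas 7 and 11 give $0<\kappa<\infty$. Proposition 9 gives the upper bound.

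Let $T$ be a simple tree of mass one, and let $O$ be an open set containing it. By the Arzelà–Ascoli theorem, the sets $\mathcal F_\theta=\mathcal F_\theta(T)$ are closed and decrease to $\mathcal F_0$ as $\theta\downarrow0$. Since $J$ has compact level sets and $J\ge\kappa\mathcal E$, Lemma 13 gives

$$\lim_{\theta\downarrow0}\ \inf_{\mathcal F_\theta\setminus O}J=\inf_{\mathcal F_0\setminus O}J>\kappa\mathcal E(T).$$

So for small $\theta$, the probability $\mathbf P(\varepsilon\mathbf S\in\mathcal F_\theta\setminus O)$ is exponentially smaller than the lower bound of Proposition 12. Hence

$$\liminf_{\varepsilon\to0}N^{-1}\log\mathbf P(\varepsilon\mathbf S\in O)\ge-\kappa\mathcal E(T).$$

Every $X$ with $0<\mathcal E(X)<\infty$ is a limit of simple trees $T$ with $\mathcal E(T)\le\mathcal E(X)$. To see this, project $\mu$ onto a large finite subtree and cut that subtree into short edges. Assign the mass of each vertex to an adjacent edge, and spread the mass of each edge uniformly. By Jensen's inequality, this does not increase $\mathcal E$.

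The lower bound at the one-point space is trivial. This proves the lower bound for all open sets. It also shows that $J=\kappa\mathcal E$, so the rate function is good. ∎

**Proof of Corollary 2.** Part (a) follows from the contraction principle and $\min_\mu\mathcal E(X,D,\mu)=|X|^\alpha$ for real trees.

For (b), suppose a tree has $k$ points at mutual distances at least $1$. The open balls of radius $1/2$ about them are disjoint, and each has length at least $1/2$. So $|X|\ge k/2$. If equality holds, each ball is a single segment and their closures cover $X$, so $X$ is the star.

The star with uniform mass is therefore the unique minimizer of $\mathcal E$ on this closed event. It is a limit of slightly larger stars, which lie in the interior of the event. Theorem 1 gives both claims.

For (c), the upper bound on the tail of $\mathbf D(x,y)$ follows from (b). For the lower bound, fix $\zeta>0$. The set $\{X:\mu^{\otimes2}(D>1)>c\}$ is open, and for small $c>0$ it contains the uniform segment of length $1+\zeta$. Apply Theorem 1 and let $\zeta\downarrow0$.

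Now substitute $a=rb$ in $G_\Lambda(r)$. The probability in the integrand is $\exp(-(\kappa+o(1))rb^{1-\alpha})$, uniformly for bounded $b$. Large $b$ are controlled by the factor $e^{-\Lambda rb}$. Laplace's method gives the decay rate $\min_{b>0}(\Lambda b+\kappa b^{1-\alpha})$, which is the stated value.

For (d), the Brownian sphere is $\mathbf S$ for $\gamma=\sqrt{8/3}$ and a suitable normalization of the metric ([MS] and [GM1, Corollary 1.4]), and $d=4$. By re-rooting invariance [LG2], $\mathbf D(x,y)$ has the law of the maximum of the snake. The explicit formula of [De] then says that $G_\Lambda(r)$ is a constant multiple of

$$\sqrt\Lambda\,\sinh^{-2}\big((2\Lambda)^{1/4}r\big).$$

Comparison with (c) gives $4(\kappa/3)^{3/4}=2^{5/4}$, that is, $\kappa=3/2$. ∎

## References

[AFS] M. Ang, H. Falconet, X. Sun, Volume of metric balls in Liouville quantum gravity. *Electron. J. Probab.* 25 (2020).

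[AHS] M. Ang, N. Holden, X. Sun, Integrability of SLE via conformal welding of random surfaces. *Comm. Pure Appl. Math.* 77 (2024); arXiv:2104.09477.

[AW] J. Ambjørn, Y. Watabiki, Scaling in quantum gravity. *Nuclear Phys. B* 445 (1995).

[CDP] W.-K. Chen, N. Dafnis, G. Paouris, Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.* 280 (2015).

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. *Publ. Math. IHÉS* 132 (2020).

[De] J.-F. Delmas, Computation of moments for the length of the one dimensional ISE support. *Electron. J. Probab.* 8 (2003).

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, Weak LQG metrics and Liouville first passage percolation. *Probab. Theory Related Fields* 178 (2020).

[DKRV] F. David, A. Kupiainen, R. Rhodes, V. Vargas, Liouville quantum gravity on the Riemann sphere. *Comm. Math. Phys.* 342 (2016).

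[DMS] B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees. *Astérisque* 427 (2021).

[DS] B. Duplantier, S. Sheffield, Liouville quantum gravity and KPZ. *Invent. Math.* 185 (2011).

[GM1] E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Invent. Math.* 223 (2021).

[GM2] E. Gwynne, J. Miller, Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Ann. Inst. Henri Poincaré Probab. Stat.* 57 (2021).

[GP] E. Gwynne, J. Pfeffer, KPZ formulas for the Liouville quantum gravity metric. *Trans. Amer. Math. Soc.* 375 (2022).

[LG1] J.-F. Le Gall, Large deviations for the CRT. arXiv:2609.12807 (2026).

[LG2] J.-F. Le Gall, Geodesics in large planar maps and in the Brownian map. *Acta Math.* 205 (2010).

[LG3] J.-F. Le Gall, Uniqueness and universality of the Brownian map. *Ann. Probab.* 41 (2013).

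[Mi] G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210 (2013).

[MS] J. Miller, S. Sheffield, Liouville quantum gravity and the Brownian map I, II. *Invent. Math.* 219 (2020); *Ann. Probab.* 49 (2021).

[Se] L. Serlet, A large deviation principle for the Brownian snake. *Stochastic Process. Appl.* 67 (1997).
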